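\documentclass{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{preremark}[thm]{Remark}
\newenvironment{remark}{\begin{preremark}\rm}{\medskip \end{preremark}}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\grad}{\nabla}
\newcommand{\lap}{\triangle}
\newcommand{\dd}{\; \mathrm{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}

\title{Lower bounds for polycrystals in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine exactly which effective conductivities of a three dimensional polycrystal attain the lower bound of Avellaneda, Cherkaev, Lurie and Milton. The answer follows from a new lower bound, valid for every microstructure, which excludes all the points of their bound that laminates do not reach.
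\end{abstract}

\section{Introduction}

A polycrystal is a composite whose grains are rotated copies of one anisotropic crystal. In the plane, the set of its possible effective conductivities is known (see \cite{milton}). In three dimensions, Avellaneda, Cherkaev, Lurie and Milton \cite{aclm} proved in 1988 a lower bound that confines the eigenvalues of the effective conductivity to one side of a surface. If the crystal is uniaxial, the isotropic point of this surface is attained by the sphere assemblage of Schulgasser \cite{schulgasser}. The problem of deciding which points of the surface are attained has remained open.

The progress that we know of has come from constructions. Nesi and Milton \cite{nesimilton} used laminates of infinite rank to attain a region of the surface, including the isotropic point, for a general crystal. Albin, Nesi and Palombaro enlarged that region \cite{anp1} and proved that the enlarged region is stable under lamination \cite{anp2}. This does not say what other microstructures can do, and a gap remained between their region and the part of the surface allowed by the known bounds.

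In this paper we close the gap. We add a nonnegative term to the lower bound of \cite{aclm}, and we show that every point of the surface where this term vanishes is attained. The result is an explicit necessary and sufficient condition for attainability, for every crystal. In particular, any point of the surface that can be reached by some microstructure can be reached by laminates.

Let $\Sigma=\diag(\sigma_1,\sigma_2,\sigma_3)$, with $\sigma_1\geq\sigma_2\geq\sigma_3>0$, be the conductivity of the crystal. A periodic polycrystal is a coefficient
\[ \sigma(x)=R(x)\,\Sigma\, R(x)^T, \]
where $R:\R^3\to SO(3)$ is a Borel function, periodic with respect to the unit cube $Q$. Its effective conductivity is the symmetric matrix $A$ defined by
\begin{equation} \label{e:cell}
\langle Av,v\rangle=\min_{u\in H^1_{per}(Q)}\int_Q \langle \sigma(x)(v+\grad u),v+\grad u\rangle \dd x .
\end{equation}
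We write $G$ for the closure of the set of all these matrices. This is the $G$-closure of the crystal.

Let $\theta$ be the only positive number such that $\sum_i \theta/(\theta+\sigma_i)=1$. Following \cite{nesimilton}, we describe a conductivity $A$ by the matrix
\[ S_A=\theta(\theta I+A)^{-1}. \]
For the crystal we write $S=S_\Sigma=\diag(s_1,s_2,s_3)$. Thus $0<s_1\leq s_2\leq s_3$ and $\tr S=1$. The lower bound of \cite{aclm} says that
\begin{equation} \label{e:aclm}
\tr S_A\leq 1 \qquad \text{for all } A\in G.
\end{equation}

We denote the eigenvalues of a symmetric matrix $X$ by $m_1\leq m_2\leq m_3$. If $X$ is positive definite, we associate with it the polynomial
\begin{equation} \label{e:q}
q_X(d)=6+2d\,(b-a)-d(d-1)\,ab, \qquad \text{where } a=1-\frac{m_1}{m_2},\quad b=\frac{m_3}{m_2}-1 .
\end{equation}
Both $q_X(0)=6$ and $q_X(3)=6(1-a)(1+b)$ are positive. If the crystal has three distinct conductivities, then $q_S$ is a quadratic polynomial with a negative leading coefficient. It therefore has two roots
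\[ d_-<0 \qquad\text{and}\qquad d_+>3 . \]
Our first theorem refines \eqref{e:aclm}.

\begin{thm} \label{t:bound}
Assume that $\sigma_1>\sigma_2>\sigma_3$. Every $A\in G$ satisfies
\[ \tr S_A\leq 1-E, \]
where
\[ E=c\,\max\big(0,\,-q_{S_A}(d_-),\,-q_{S_A}(d_+)\big)^2 \]
and $c>0$ depends only on $\Sigma$.
\end{thm}

The second theorem answers the question of attainability.

\begin{thm} \label{t:attain}
Let $A$ be a positive definite symmetric matrix with $\tr S_A=1$.
\begin{enumerate}
\item[(i)] If $\sigma_1>\sigma_2>\sigma_3$, then $A\in G$ if and only if
\begin{equation} \label{e:region}
q_{S_A}(d_-)\geq0 \qquad\text{and}\qquad q_{S_A}(d_+)\geq 0 .
\end{equation}
\item[(ii)] If $\Sigma$ has a repeated eigenvalue, then $A\in G$ if and only if $S_A$ is a rotation of a matrix in the segment that joins $S$ to $I/3$.
\end{enumerate}
\end{thm}

The new statements are Theorem \ref{t:bound} and the necessity of the conditions in Theorem \ref{t:attain}. Their sufficiency rests on the laminates of \cite{nesimilton} and \cite{anp1}. We include a short proof of it because we need the attained set in the precise form \eqref{e:region}.

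We do not compute the constant $c$, but we show in Proposition \ref{p:sharp} that the exponent $2$ in $E$ cannot be lowered. We do not determine the part of the boundary of $G$ that lies off the surface $\tr S_A=1$.

The proof of Theorem \ref{t:bound} has points in common with the argument that Silvestre used for multiphase composites in \cite{silvestre2010}, and which goes back to \cite{silvestre2007}. There one replaces the vector field in the cell problem by the gradient of a scalar potential $p$, isolates the classical bound with the identity $\int|D^2p|^2=\int|\lap p|^2$, and studies the remainder with estimates on the distribution of $D^2p$. In \cite{silvestre2010}, a BMO estimate controls $D^2p$ on a phase of small volume. We use that estimate on the small set where the potential is far from convex. The fact that the fields are Hessians when \eqref{e:aclm} is an equality is already in \cite{aclm} and \cite{nesimilton}.

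Since we must bound the remainder from below, we need one more ingredient, which is to count the critical points of the potential. This way of proving integral inequalities for Hessians is due to \v{S}ver\'ak \cite{sverak}. Morse theory was recently used by Guerra \cite{guerra} to prove the quasiconvexity of the Burkholder function on symmetric matrices.

Let us look at the set described by \eqref{e:region}. In the coordinates $(a,b)$ it is a quadrilateral with two sides on the axes and two sides that are arcs of hyperbolas. Its vertices are the isotropic point $(0,0)$, the uniaxial points $(3/d_+,0)$ and $(0,-3/d_-)$, and the crystal. For example, if $\Sigma=\diag(5,2,1)$, then $\theta=1$ and $d_\pm=(1\pm\sqrt{97})/2$. The matrix
\[ A=\diag\left(\frac{11}4,\frac{11}4,\frac87\right) \]
satisfies \eqref{e:aclm} with equality, and it satisfies the trivial bounds \eqref{e:trivial} strictly. However, $q_{S_A}(d_-)=6+\frac32 d_-<0$, so a whole neighborhood of $A$ is disjoint from $G$.

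Section \ref{s:trivial} collects the trivial bounds and some standard facts about $G$. In section \ref{s:aclm} we reprove \eqref{e:aclm}, keeping track of the remainder, and we construct the potential. Theorem \ref{t:bound} is proved in section \ref{s:new} and Theorem \ref{t:attain} in section \ref{s:attain}. Two lemmas about Hessians are left for the appendix. We write $|X|$ for the Frobenius norm of a matrix. Unless we say otherwise, $C$ and $c$ are positive constants that depend only on $\Sigma$.

\section{The trivial bounds}
\label{s:trivial}

The choice $u=0$ in \eqref{e:cell} gives $A\leq\int_Q\sigma \dd x$. Since $\sigma\geq\sigma_3I$, Jensen's inequality gives $A\geq\sigma_3I$. Hence every $A\in G$ satisfies
\begin{equation} \label{e:trivial}
\sigma_3I\leq A\leq\sigma_1I, \qquad \tr A\leq\tr\Sigma .
\end{equation}
In particular $G$ is compact, and
\begin{equation} \label{e:wiener}
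s_1I\leq S_A\leq s_3I .
\end{equation}

Adding \eqref{e:cell} over the columns of a symmetric matrix $B$, we obtain the vector form of the cell problem,
\begin{equation} \label{e:vector}
\tr(BAB)=\min_{U\in H^1_{per}(Q,\R^3)}\int_Q\tr\big((B+DU)^T\sigma\,(B+DU)\big)\dd x .
\end{equation}
Here the columns of $DU$ are the gradients of the components of $U$.

The laminate of two conductivities $A_0$ and $A_1$, with unit normal $\nu$ and volume fractions $\mu$ and $1-\mu$, is the matrix $A$ given by
\begin{equation} \label{e:laminate}
\langle Av,v\rangle=\min\big(\mu\langle A_0v_0,v_0\rangle+(1-\mu)\langle A_1v_1,v_1\rangle\big).
\end{equation}
The minimum is over the pairs such that $\mu v_0+(1-\mu)v_1=v$ and $v_1-v_0$ is parallel to $\nu$. The minimizer is characterized by $\langle A_0v_0,\nu\rangle=\langle A_1v_1,\nu\rangle$, and it satisfies $Av=\mu A_0v_0+(1-\mu)A_1v_1$.

The set $G$ coincides with the set of constant $H$-limits of sequences of polycrystals (see \cite{raitums}). We use two standard consequences of this, and only in section \ref{s:attain}: $G$ is invariant under rotations, and a laminate of two elements of $G$ belongs to $G$.

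\section{The Avellaneda-Cherkaev-Lurie-Milton lower bound}
\label{s:aclm}

For every periodic vector field $U$ in $H^1$, two integrations by parts give
\begin{equation} \label{e:null}
\int_Q\tr\big((DU)^2\big)\dd x=\int_Q(\dv U)^2\dd x .
\end{equation}
When $U=\grad p$, this becomes
\begin{equation} \label{e:hessian}
\int_Q|D^2p|^2\dd x=\int_Q|\lap p|^2\dd x .
\end{equation}

Let $A$ be the effective conductivity of a periodic polycrystal, and let $B=S_A$. Let $U$ be the minimizer in \eqref{e:vector} and $F=B+DU$. We write $S_\sigma$ for the field $S_{\sigma(x)}=R(x)SR(x)^T$. Since $\sigma=\theta(S_\sigma^{-1}-I)$ and $A=\theta(B^{-1}-I)$, the identities \eqref{e:vector} and \eqref{e:null} give
\begin{align*}
\tr B-|B|^2&=\int_Q\tr(F^TS_\sigma^{-1}F)-|F|^2\dd x,\\
(\tr B)^2-|B|^2&=\int_Q(\tr F)^2-\tr(F^2)\dd x .
\end{align*}
We subtract them and express the result in terms of $Z=F-(\tr F)S_\sigma$. Using $\tr S_\sigma=1$, we get
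\[ \tr B\,(1-\tr B)=\int_Q\tr(Z^TS_\sigma^{-1}Z)-\frac12|Z-Z^T|^2\dd x . \]
In an orthonormal basis that diagonalizes $S_\sigma$, the first term of the integrand is $\sum_{i,j}Z_{ij}^2/s_i$. For $i\neq j$ we have $s_i+s_j\leq1-s_1$, and
\[ (Z_{ij}-Z_{ji})^2\leq(s_i+s_j)\left(\frac{Z_{ij}^2}{s_i}+\frac{Z_{ji}^2}{s_j}\right). \]
Therefore
\begin{equation} \label{e:remainder}
\tr B\,(1-\tr B)\geq s_1\int_Q\tr(Z^TS_\sigma^{-1}Z)\dd x\geq s_1\int_Q|Z|^2\dd x .
\end{equation}
This proves \eqref{e:aclm}. It also allows us to pass from $U$ to a scalar potential.

\begin{lemma} \label{l:potential}
Let $A$ be the effective conductivity of a periodic polycrystal and $B=S_A$. Let $\eps\in(0,1]$ be such that $1-\tr B\leq\eps^2$. There is a smooth periodic function $p$ for which
\[ M=B+D^2p,\qquad \lambda=(\tr M)^+,\qquad g=|M-\lambda S_\sigma| \]
satisfy $\norm{M}_{L^2(Q)}\leq C$ and $\norm{g}_{L^2(Q)}\leq C\eps$.
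\end{lemma}

\begin{proof}
We have $\norm F_{L^2}\leq C$ by \eqref{e:vector} and $\norm Z_{L^2}\leq C\eps$ by \eqref{e:remainder}. Let $p$ be a periodic solution of $\lap p=\dv U$. Integrating by parts and using \eqref{e:hessian} and \eqref{e:null},
\[ \int_Q|DU-D^2p|^2\dd x=\int_Q|DU|^2-(\dv U)^2\dd x=\frac12\int_Q|Z-Z^T|^2\dd x\leq C\eps^2 . \]
We mollify $p$, changing $D^2p$ by at most $\eps$ in $L^2$. With $\tau=\tr M$ and $g_0=|M-\tau S_\sigma|$, we then have $\norm M_{L^2}\leq C$ and $\norm{g_0}_{L^2}\leq C\eps$. Since $g\leq g_0+\tau^-$, it remains to estimate the negative part $\tau^-$.

We use a planar inequality from \cite{sverak}, whose proof we recall. Let $X'$ denote the upper left $2\times2$ block of $X$. Fix $x_3$ and let $v(x')=\frac12\langle B'x',x'\rangle+p(x',x_3)$. The gradient of $v$ induces a map from $\R^2/\mathbb Z^2$ to $\R^2/B'\mathbb Z^2$. For each $y\in\R^2$ the function $v(x')-\langle y,x'\rangle$ has a minimum, so this map is still onto when restricted to $\{M'\geq0\}$. By the area formula and integration in $x_3$,
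\[ \int_{Q\cap\{M'\geq0\}}\det M'\dd x\geq\det B'=\int_Q\det M'\dd x . \]
Thus the integral of $\det M'$ over $Q\setminus\{M'\geq0\}$ is not positive. Since $S_\sigma'\geq s_1I$, we have $\det M'\geq\frac12s_1^2\tau^2-Cg_0^2$ everywhere. It follows that
\[ \int_{Q\setminus\{M'\geq0\}}\tau^2\dd x\leq C\eps^2 . \]
At the points where $M'\geq0$ and $\tau<0$, we have $0\leq M_{11}\leq s_1\tau+g_0$, so $\tau^-\leq g_0/s_1$. Hence $\norm{\tau^-}_{L^2}\leq C\eps$.
\end{proof}

\section{New lower bounds}
\label{s:new}

Lemma \ref{l:potential} says that if \eqref{e:aclm} is almost an equality, then $S_A$ is the average of a Hessian whose eigenvalues are almost proportional to $(s_1,s_2,s_3)$. In this section we show that this restricts $S_A$.

For a symmetric matrix $X$ and $t\in\R$, we define
\begin{align*}
\Phi_t(X)&=(t-m_1)^+\,(t-m_2)^+\,(m_3-t),\\
\Psi_t(X)&=(t-m_1)\,(m_2-t)^+\,(m_3-t)^+ .
\end{align*}
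In other words, $\Phi_t(X)=\det(X-tI)$ when $m_2<t$, $\Psi_t(X)=-\det(X-tI)$ when $m_2>t$, and they are zero otherwise. Both functions are quasiconvex on symmetric matrices, in the following sense.

\begin{lemma} \label{l:morse}
For every symmetric matrix $B$, every periodic $\varphi\in C^{1,1}(\R^3)$ and every $t \in \R$,
\[ \Phi_t(B)\leq\int_Q\Phi_t(B+D^2\varphi)\dd x,\qquad \Psi_t(B)\leq\int_Q\Psi_t(B+D^2\varphi)\dd x . \]
\end{lemma}

In the rest of this section $B$, $\eps$, $p$, $M$, $\lambda$ and $g$ are as in Lemma \ref{l:potential}. We cannot use Lemma \ref{l:morse} directly with $\varphi=p$, because the integrands grow cubically and $g$ is small only in $L^2$. We first modify $p$ on a small set.

\begin{lemma} \label{l:convex}
There are a periodic function $\hat p\in C^{1,1}(\R^3)$ and a set $N\subset Q$, with $|N|\leq C\eps^2$, such that $\hat M=B+D^2\hat p$ satisfies $\hat M\geq-I$ almost everywhere, and $\hat M=M$ almost everywhere in $Q\setminus N$.
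\end{lemma}

These two lemmas are proved in the appendix. To control the error made on $N$ we use the estimate on small sets from \cite[Lemma 4.1]{silvestre2010}, which is a consequence of the John-Nirenberg inequality. It states that if $f\in BMO(Q)$ has average zero and $\Omega\subset Q$ is measurable, then
\begin{equation} \label{e:bmo}
\int_\Omega|f|^2\dd x\leq C\norm f_{BMO}^2\,|\Omega|\,(1-\log|\Omega|)^2 ,
\end{equation}
with an absolute constant $C$. In our setting it has the following consequence.

\begin{lemma} \label{l:small}
Let $L\geq1$, and let $\Omega\subset Q$ be a measurable set such that $|M|\leq L$ in $Q\setminus\Omega$. Then
\[ \int_\Omega|M|^2\dd x\leq CL^2\,|\Omega|\,(1-\log|\Omega|)^2+C\eps^2 . \]
\end{lemma}

\begin{proof}
Let $X^\circ=X-\frac13(\tr X)I$ and $\tau=\tr M$. For a periodic field $Y$ of traceless symmetric matrices, let $TY=\frac32\lap^{-1}\dv\dv Y$, normalized to have average zero. The Fourier multiplier of $T$ is $\frac32(\xi\otimes\xi/|\xi|^2)^\circ$. Thus $T$ has norm $\sqrt{3/2}$ on $L^2$, and it is bounded from $L^\infty$ to BMO (see \cite{stein}). Moreover $TM^\circ=\lap p$, so
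\[ \tau=\tr B+T(M^\circ\chi_{Q\setminus\Omega})+T(M^\circ\chi_\Omega). \]
Since $|S^\circ|^2=|S|^2-\frac13<\frac23$, the number $\kappa=\sqrt{3/2}\,|S^\circ|$ is less than one. Also $\sqrt{3/2}\,|M^\circ|\leq\kappa|\tau|+2g$. We apply \eqref{e:bmo} to the second term and the $L^2$ bound to the third, and obtain
\[ \norm\tau_{L^2(\Omega)}\leq CL\,|\Omega|^{1/2}(1-\log|\Omega|)+\kappa\norm\tau_{L^2(\Omega)}+C\eps . \]
The lemma follows because $\kappa<1$ and $|M|\leq|\tau|+g$.
\end{proof}

We can now compare $B$ with exact multiples of $S$.

\begin{prop} \label{p:compare}
There are bounded measurable functions $\lambda,\tilde\lambda:Q\to[0,\infty)$, independent of $t$, such that
\begin{align}
\Phi_t(B)&\leq\int_Q\Phi_t(\lambda(x)S)\dd x+C(1+t)^3\eps &&\text{for } t\geq0, \label{e:phi}\\
\Psi_t(B)&\leq\int_Q\Psi_t(\tilde\lambda(x)S)\dd x+C\eps &&\text{for } 0\leq t\leq1. \label{e:psi}
\end{align}
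\end{prop}

\begin{proof}
The function $\lambda$ is the one in Lemma \ref{l:potential}. It is bounded because $p$ is smooth. We apply Lemma \ref{l:morse} to $\hat p$ and estimate the integrals over $N$ and $Q\setminus N$ separately. Almost everywhere in $Q\setminus N$ we have $\hat M=M\geq-I$, and the eigenvalues of $M$ satisfy $|m_i-\lambda s_i|\leq g$.

We start with \eqref{e:phi}. From $\hat M\geq-I$ we get $\Phi_t(\hat M)\leq(1+t)^2\tr(\hat M+I)$. The fields $M$ and $\hat M$ have the same average and agree outside $N$. Hence
\[ \int_N\Phi_t(\hat M)\dd x\leq(1+t)^2\int_N\tr(M+I)\dd x\leq C(1+t)^2|N|^{1/2}\leq C(1+t)^2\eps . \]
In $Q\setminus N$, the first two factors in the definition of $\Phi_t$ are at most $1+t$, both for $M$ and for $\lambda S$. Changing one factor at a time gives
\[ \Phi_t(M)\leq\Phi_t(\lambda S)+C(1+t)^2(1+|M|)\,g . \]
The last term has integral at most $C(1+t)^2\eps$. Finally $\Phi_t(\lambda S)\geq-t^3$, so extending the integral of $\Phi_t(\lambda S)$ to $N$ costs at most $t^3|N|$. This proves \eqref{e:phi}.

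For \eqref{e:psi} we may assume that $\eps$ is smaller than a constant depending on $\Sigma$, since otherwise $\tilde\lambda=0$ works. Let $H(X)=(\tr X)^2-|X|^2$. For $0\leq t\leq1$ and $X\geq-I$ we have
\begin{equation} \label{e:psi-growth}
\Psi_t(X)\leq2\,m_2^+m_3^+\leq\min\big(H(X+I),\,2|X|^2\big).
\end{equation}
By \eqref{e:hessian}, both $H(\hat M+I)$ and $H(M+I)$ have average $H(B+I)$. Therefore
\begin{equation} \label{e:psi-N}
\int_N\Psi_t(\hat M)\dd x\leq\int_NH(M+I)\dd x\leq C\eps^2+C\int_N|M|^2\dd x .
\end{equation}

We split $Q\setminus N$ into the set $P$ where $s_1\lambda\geq2(1+g)$ and the remaining set $P_0$. In $P$, all the eigenvalues of $M-tI$ are at least $s_1\lambda/2$, and $|M|\leq2\lambda$. Thus $\Psi_t(M)\leq-c|M|^3$ in $P$. In $P_0$ we have $\lambda+|M|\leq C(1+g)$.

Let $\tilde\lambda=\lambda$ in $P_0\cap\{g\leq1\}$, and $\tilde\lambda=0$ in the rest of $Q$. Note that $\Psi_t(0)=0$. Then
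\[ \Psi_t(M)\leq\Psi_t(\tilde\lambda S)+C(g+g^2)\qquad\text{in } P_0 . \]
Where $g\leq1$, this holds because $\Psi_t$ is a Lipschitz function of the eigenvalues on bounded sets. Where $g>1$, it follows from \eqref{e:psi-growth}. Together with \eqref{e:psi-N}, we have proved that
\begin{equation} \label{e:almost}
\Psi_t(B)\leq\int_Q\Psi_t(\tilde\lambda S)\dd x+C\eps+C\int_N|M|^2\dd x-cJ,\qquad J=\int_P|M|^3\dd x .
\end{equation}

Now we apply Lemma \ref{l:small} with $L=\eps^{-1/4}$ and $\Omega=N\cup\{|M|>L\}$. Since $\eps$ is small, $g>1$ at the points of $P_0$ where $|M|>L$. Hence $|\Omega|\leq C\eps^2+L^{-3}J$. The function $s(1-\log s)^2$ is increasing for $s<1/e$, so it is bounded by $C(s+\eps^2)(\log\eps)^2$ on $[0,1]$. We conclude that
\[ \int_N|M|^2\dd x\leq C(\log\eps)^2\big(\eps^{3/2}+\eps^{1/4}J\big). \]
For small $\eps$, the multiple of $J$ is absorbed by the last term of \eqref{e:almost}, and \eqref{e:psi} follows.
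\end{proof}

It remains to integrate in $t$ against the right power. This is the device by which the Burkholder functions are obtained from a single function in \cite{bms}.

\begin{proof}[Proof of Theorem \ref{t:bound}]
Let $X$ be positive definite, with $a$ and $b$ as in \eqref{e:q}. For $t=m_2r$,
\[ \det(X-tI)=m_2^3\big((1-r)^3+(b-a)(1-r)^2-ab\,(1-r)\big). \]
For $j=1,2,3$, the number $j!/\big((d-3)(d-2)\cdots(d-3+j)\big)$ equals $\int_0^1(1-r)^jr^{d-4}\dd r$ if $d>3$, and it equals $-\int_1^\infty(1-r)^jr^{d-4}\dd r$ if $d<0$. Therefore
\begin{equation} \label{e:mellin}
-\frac{m_2^d\;q_X(d)}{d(d-1)(d-2)(d-3)}=
\begin{cases}
\displaystyle\int_0^\infty\Psi_t(X)\,t^{d-4}\dd t &\text{if } d>3,\\[3mm]
\displaystyle\int_0^\infty\Phi_t(X)\,t^{d-4}\dd t &\text{if } d<0 .
\end{cases}
\end{equation}
The denominator is positive in both cases.

By continuity, it is enough to prove the theorem when $A$ comes from a periodic polycrystal. Let $t_0$ be the middle eigenvalue of $B=S_A$. By \eqref{e:wiener}, $s_1\leq t_0<1$.

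Take first $d=d_+$. For any $\rho>0$, the function $t\mapsto\Psi_t(\rho S)\,t^{d-4}$ is nonpositive for $t<\rho s_1$ and nonnegative afterwards. Its integral over $(0,\infty)$ is zero by \eqref{e:mellin}, because $q_S(d)=0$. Hence
\[ \int_0^{t_0}\Psi_t(\rho S)\,t^{d-4}\dd t\leq0, \]
and this is also true for $\rho=0$. We multiply \eqref{e:psi} by $t^{d-4}$ and integrate over $(0,t_0)$. Since $\Psi_t(B)=0$ for $t\geq t_0$, the identity \eqref{e:mellin} gives $-q_B(d_+)\leq C\eps$.

Take now $d=d_-$. For $\rho>0$, the function $t\mapsto\Phi_t(\rho S)\,t^{d-4}$ is nonnegative for $t<\rho s_3$ and nonpositive afterwards, and its integral is again zero. Hence
\[ \int_{t_0}^\infty\Phi_t(\rho S)\,t^{d-4}\dd t\leq0, \]
which also holds for $\rho=0$. We multiply \eqref{e:phi} by $t^{d-4}$ and integrate over $(t_0,\infty)$. The error term is integrable because $d<0$. Since $\Phi_t(B)=0$ for $t\leq t_0$, we get $-q_B(d_-)\leq C\eps$.

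Both estimates hold for every $\eps\in(0,1]$ with $\eps^2\geq1-\tr B$. This proves the theorem.
\end{proof}

\begin{remark} \label{r:uniaxial}
Proposition \ref{p:compare} does not require the $\sigma_i$ to be distinct. If $s_1=s_2$, then $\Psi_t(\rho S)\leq0$ for all $t$ and all $\rho\geq0$. If $s_2=s_3$, the same is true of $\Phi_t(\rho S)$. Thus, for $A\in G$ and $0\leq t\leq1$,
\begin{align*}
\Psi_t(S_A)&\leq C(1-\tr S_A)^{1/2}\qquad\text{if } \sigma_1=\sigma_2,\\
\Phi_t(S_A)&\leq C(1-\tr S_A)^{1/2}\qquad\text{if } \sigma_2=\sigma_3 .
\end{align*}
These bounds take the place of Theorem \ref{t:bound} for uniaxial crystals.
\end{remark}

\section{Attainability}
\label{s:attain}

For a positive definite symmetric matrix $X$, let
\[ A_X=\theta\big((\tr X)X^{-1}-I\big). \]
This matrix is positive definite and $S_{A_X}=X/\tr X$. Thus the matrices $A_X$ are exactly those for which \eqref{e:aclm} is an equality.

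The following observation is from \cite{nesimilton}. Suppose that $X_0$ and $X_1$ are positive definite, $0<\mu<1$, and
\begin{equation} \label{e:rankone}
X=\mu X_0+(1-\mu)X_1,\qquad X_1-X_0=h\,\nu\otimes\nu .
\end{equation}
Then $A_X$ is a laminate of $A_{X_0}$ and $A_{X_1}$. Indeed, for any vector $w$, the fields $v_i=X_iw$ differ by a multiple of $\nu$. The currents $A_{X_i}v_i=\theta((\tr X_i)w-X_iw)$ have the same normal component, and their average is $A_XXw$.

To avoid an explicit discussion of laminates of infinite rank, we measure the distance from $A_X$ to $G$ by
\[ k(X)=\min\{k\geq1:\ k^{-1}\tilde A\leq A_X\leq k\tilde A\ \text{ for some }\tilde A\in G\}. \]
The function $k$ is locally Lipschitz and invariant under rotations and dilations. It equals one exactly when $A_X\in G$.

\begin{lemma} \label{l:contract}
Assume \eqref{e:rankone}, with $X_0$ and $X_1$ in a fixed compact set of positive definite matrices. If $K\geq\max(k(X_0),k(X_1))$, then
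\[ k(X)\leq K-c\,\mu\,(K-k(X_0)), \]
where $c>0$ depends on $\Sigma$ and on the compact set.
\end{lemma}

\begin{proof}
Let $\tilde A_i\in G$ realize $k(X_i)$, and let $\tilde A\in G$ be their laminate with the same $\nu$ and $\mu$. Given $v$, let $(v_0,v_1)$ be the minimizer in \eqref{e:laminate} for $\tilde A$. Using it as a competitor for $A_X$, we get
\[ \langle A_Xv,v\rangle\leq K\langle\tilde Av,v\rangle-\mu\,(K-k(X_0))\langle\tilde A_0v_0,v_0\rangle . \]
The vectors $v_0$ and $v_1$ have the same tangential part and the same normal flux. Hence $|v_1|\leq C|v_0|$, and so $\langle\tilde A_0v_0,v_0\rangle\geq c\langle\tilde Av,v\rangle$. This gives the required bound for $A_X$ in terms of $\tilde A$. Exchanging the roles of the two laminates gives the other one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:attain}]
We begin with (i). The condition \eqref{e:region} is necessary by Theorem \ref{t:bound}. For the converse, let $\mathcal R$ be the cone of positive definite matrices $X$ with $q_X(d_\pm)\geq0$. We must prove that $k=1$ in $\mathcal R$. With $d=d_+$ and $\delta=-d_-$, the two inequalities give
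\[ a\leq\frac{6+2db}{2d+d(d-1)b}\leq\frac3{d}<1,\qquad b\leq\frac{6+2\delta a}{2\delta+\delta(\delta+1)a}\leq\frac3\delta . \]
So $\mathcal R$ is compact modulo dilations, and $k$ attains its maximum $K$ on $\mathcal R$. We assume that $K>1$, and we will show that $k(X)<K$ for every $X\in\mathcal R$.

Suppose first that $q_X(d)=0$, where $d$ is one of the roots $d_\pm$. Call the other root $d'$. We may assume that $X=\diag(1-a,1,1+b)$. With $\gamma=2/(d-1)$, the equation $q_X(d)=0$ reads
\[ (a-\gamma)(b+\gamma)=\frac{2(d-3)}{d(d-1)^2}>0 . \]
The two factors have a nonnegative sum, so both are positive. Hence there is a unit vector $\nu=(\nu_1,0,\nu_3)$, with $\nu_1\nu_3\neq0$, such that $b\nu_1^2-a\nu_3^2=-\gamma$ holds; that is, $a\nu_3^2-b\nu_1^2=\gamma$. Let
\begin{equation} \label{e:line}
X(h)=X+h\,\nu\otimes\nu .
\end{equation}
The eigenvalues of $X(h)$ are $1$, $1+\alpha$ and $1+\beta$, where
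\[ \alpha+\beta=b-a+h,\qquad \alpha\beta=-ab-\gamma h . \]
As $h$ varies, the point $(\alpha+\beta,\alpha\beta)$ runs through the whole line
\begin{equation} \label{e:ell}
\ell_d(\alpha,\beta):=6+2d(\alpha+\beta)+d(d-1)\alpha\beta=0 .
\end{equation}
If $\alpha\beta\leq0$ and $X(h)$ is positive definite, then its middle eigenvalue is $1$ and $q_{X(h)}(d)=\ell_d(\alpha,\beta)=0$.

The lines \eqref{e:ell} for $d$ and $d'$ have different slopes, and they meet at the point that corresponds to $S/s_2$. So there is an $h_0$ for which $X(h_0)$ is a rotation of $S/s_2$, and $k(X(h_0))=1$. If $h_0=0$ we are done. Otherwise $q_X(d')>0$, and we claim that
\begin{equation} \label{e:tangent}
\operatorname{dist}(X(h),\mathcal R)=O(h^2)\qquad\text{as } h\to0 .
\end{equation}
For small $h$ with $\alpha\beta\leq0$, the matrix $X(h)$ belongs to $\mathcal R$. The case $\alpha\beta>0$ occurs for arbitrarily small $h$ only if $ab=0$. We can then label the eigenvalues so that $\alpha=O(h)$ and $\beta=-3/d+O(h)$. The middle eigenvalue is $1+\alpha$, and
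\begin{align*}
q_{X(h)}(d)=\ell_d\Big(\frac{-\alpha}{1+\alpha},\frac{\beta-\alpha}{1+\alpha}\Big)&=6+2d\beta+(3-d)\alpha+O(h^2)\\
&=\ell_d(\alpha,\beta)+O(h^2)=O(h^2).
\end{align*}
For fixed $\alpha$, the value of $q(d)$ is affine in $\beta$ with slope $2d+O(h)$. A change of order $h^2$ in $\beta$ makes it zero and keeps $q(d')$ positive. This proves \eqref{e:tangent}.

We apply Lemma \ref{l:contract} with $X_0=X(h_0)$, $X_1=X(-\eta h_0)$ and $\mu=\eta/(1+\eta)$. By \eqref{e:tangent}, $k(X_1)\leq K+O(\eta^2)$. Thus, for small $\eta>0$,
\[ k(X)\leq K+O(\eta^2)-\frac{c\,\eta}{1+\eta}(K-1)<K . \]

Suppose now that $q_X(d_\pm)>0$. Let $\nu$ be a unit eigenvector for the smallest eigenvalue of $X$. Subtracting a multiple of $\nu\otimes\nu$ increases $a$ toward $1$, so we reach a matrix $X_0\in\mathcal R$ at which one of the two inequalities is an equality. We already know that $k(X_0)<K$. Adding a small multiple of $\nu\otimes\nu$ to $X$ gives a matrix $X_1\in\mathcal R$. Lemma \ref{l:contract} yields $k(X)<K$ again. This contradiction proves (i).

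We turn to (ii). Let $A\in G$ with $\tr S_A=1$. If $s_1=s_2$, Remark \ref{r:uniaxial} gives $\Psi_t(S_A)\leq0$ for all $t\in[0,1]$. Since $\Psi_t$ is positive for $m_1<t<m_2$, the two smallest eigenvalues of $S_A$ coincide. By \eqref{e:wiener}, their common value lies in $[s_1,1/3]$, which is the stated condition. The case $s_2=s_3$ is the same, using $\Phi_t$.

Conversely, we approximate $\Sigma$ by crystals $\Sigma_j$ with distinct conductivities. The corresponding numbers $\theta_j$ converge to $\theta$. Since $q_I\equiv6$, part (i) shows that $2\theta_jI$ lies in the $G$-closure of $\Sigma_j$. By \eqref{e:cell}, the effective conductivity depends continuously on the crystal, uniformly in $R$. Hence $A_I=2\theta I\in G$. The matrix $S-s_2I$ has rank at most one, so \eqref{e:rankone} gives $A_X\in G$ for all $X$ between $S$ and $s_2I$. Dividing by the trace, we obtain the segment from $S$ to $I/3$.
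\end{proof}

We finish by showing that $E$ has the correct order.

\begin{prop} \label{p:sharp}
Let $\sigma_1>\sigma_2>\sigma_3$ and $d\in\{d_-,d_+\}$. There is a smooth curve $A(\omega)$ in $G$ such that, as $\omega\to0$,
\[ \tr S_{A(\omega)}=1+O(\omega^2),\qquad q_{S_{A(\omega)}}(d)=c_0\,\omega+O(\omega^2), \]
with $c_0\neq0$. In particular, Theorem \ref{t:bound} fails if the exponent $2$ is replaced by a smaller one.
\end{prop}

\begin{proof}
Consider the line \eqref{e:line} through $X=S/s_2$. For a small $h\neq0$ of the appropriate sign, $X(h)\in\mathcal R$, and so $A_1=A_{X(h)}\in G$. Let $A_0$ be $\Sigma$ rotated by the angle $\omega$ around $e_2$. Let $A(\omega)$ be the laminate of $A_0$ and $A_1$ with normal $\nu$ and $\mu=1/2$, and let $B=S_{A(\omega)}$. Then $A(0)=A_{X(h/2)}$, so $\tr B=1$ and $q_B(d)=0$ at $\omega=0$. By \eqref{e:aclm}, $\tr B=1+O(\omega^2)$. The vector $e_2$ is an eigenvector of $B$. Its eigenvalue $m_2$ does not depend on $\omega$, and it is the middle one for small $\omega$.

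In this proof, a prime denotes the $2\times2$ block in the plane of $e_1$ and $e_3$. By \eqref{e:laminate}, $\det A(\omega)'$ is the mean of $\det A_0'$ and $\det A_1'$ with weights proportional to $1/\langle A_i\nu,\nu\rangle$. Along \eqref{e:line}, the definition of $A_X$ and \eqref{e:ell} give
\[ \det A_{X(h)}'=\theta^2\Big(1+\frac{\tr X(h)}{\det X(h)}\Big),\qquad \det X(h)=\frac{d-3}{d-1}\tr X(h)-\frac{2(d-3)}d . \]
It follows that $\det A_0'\neq\det A_1'$. Since $\nu_1\nu_3\neq0$, the derivative of $\langle A_0\nu,\nu\rangle$ at $\omega=0$ is not zero. Hence the same is true of
\[ \det A(\omega)'=\theta^2\Big(1+\frac{1-\tr B'}{\det B'}\Big). \]
As $\tr B'$ is stationary at $\omega=0$, $\det B'$ is not. For fixed $m_2$, the value $q_B(d)$ is an affine function of $\tr B'$ and $\det B'$, and the coefficient of $\det B'$ is $d(d-1)/m_2^2\neq0$. Thus $c_0\neq0$.
\end{proof}

\section{Appendix: The proofs of Lemmas \ref{l:morse} and \ref{l:convex}}

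The proof of Lemma \ref{l:morse} follows the argument of \cite{sverak}, with a strong Morse inequality in place of the existence of a critical point of a given index. We use the following classical statement. It is a case of the Morse inequalities under the Palais-Smale condition (see \cite[Chapter I]{chang}).

\begin{lemma} \label{l:classical}
Let $f:\R^3\to\R$ be smooth, with $|\grad f|\to\infty$ at infinity and only nondegenerate critical points. Let $n_j(f)$ be the number of critical points of index $j$, and let $r$ be smaller than all the critical values. Then
\[ n_1(f)-n_0(f)\geq\beta_1-\beta_0,\qquad\text{where }\beta_j=\dim H_j(\R^3,\{f\leq r\};\R). \]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{l:morse}]
Since $\Psi_t(X)=\Psi_0(X-tI)$ and $\Phi_t(X)=\Psi_0(tI-X)$, it is enough to consider $\Psi_0$. This function is continuous. It equals $|\det X|$ if $X$ has index one, $-|\det X|$ if $X$ has index zero, and it vanishes otherwise. By approximation, we may assume that $B$ is invertible and $\varphi$ is smooth.

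Let $\psi$ be a smooth function with compact support in an open cube $D$. For $y\in\R^3$, let
\[ f^0_y(x)=\tfrac12\langle Bx,x\rangle-\langle y,x\rangle,\qquad f_y=f^0_y+\psi . \]
By Sard's theorem, Lemma \ref{l:classical} applies to $f_y$ for almost every $y$. For very negative $r$, the sets $\{f_y\leq r\}$ and $\{f^0_y\leq r\}$ coincide. If $i$ is the index of $B$, this set is homotopy equivalent to a sphere of dimension $i-1$, and it is empty if $i=0$. Hence $\beta_j=n_j(f_y^0)$, and
\[ n_1(f_y)-n_0(f_y)\geq n_1(f^0_y)-n_0(f^0_y). \]
The critical points outside $D$ are the same for both functions, so we may count only those in $D$. Integrating in $y$ and using the area formula, we get
\[ \int_D\Psi_0(B+D^2\psi)\dd x\geq|D|\,\Psi_0(B). \]

For an integer $n$, we take $D=(-n-1,n+1)^3$ and $\psi=\zeta_n\varphi$. Here $\zeta_n$ is a cutoff that equals one in $[-n,n]^3$ and whose $C^2$ norm is bounded independently of $n$. The boundary layer contributes $O(n^2)$. We divide by $|D|$ and let $n\to\infty$.
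\end{proof}

\begin{proof}[Proof of Lemma \ref{l:convex}]
Let $v(x)=\frac12\langle Bx,x\rangle+p(x)$ and $u=v+\frac12|x|^2$. Let $\hat u$ be the convex envelope of $u$, and define $\hat p=p+\hat u-u$. An integer translation changes $u$ by an affine function, so $\hat p$ is periodic.

If $D^2u\leq2\Lambda I$, then for every vector $z$ the function $\frac12(\hat u(\cdot+z)+\hat u(\cdot-z))-\Lambda|z|^2$ is convex and lies below $u$. It therefore lies below $\hat u$. Thus $\hat u$ is convex and semiconcave, and so it is $C^{1,1}$. We have $\hat M=D^2\hat u-I\geq-I$. Moreover $\hat M=M$ almost everywhere in $Q\setminus N$, where $N=\{x\in Q:\hat u(x)<u(x)\}$. It remains to estimate $|N|$.

Let $g^*$ be the square root of the Hardy-Littlewood maximal function of $g^2$. We claim that for all $x,y\in\R^3$,
\begin{equation} \label{e:below}
v(y)-v(x)-\langle\grad v(x),y-x\rangle\geq-C\,g^*(x)\,|y-x|^2 .
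\end{equation}
We may take $x=0$ and $y\neq0$. Along any path $w(s)$, the derivative of $v(w)+\langle\grad v(w),y-w\rangle$ is $\langle M(w)\dot w,y-w\rangle$. We use the broken line from $0$ to $y$ through a point $z$. The left hand side of \eqref{e:below} is then
\begin{equation} \label{e:path}
\int_0^1\langle M(sz)z,y-sz\rangle+s\,\langle M(y+s(z-y))(z-y),z-y\rangle\dd s .
\end{equation}
Let $\eta=s_1/8$ and $z=y/2+\zeta$ with $|\zeta|<\eta|y|$. Then $|z|\geq|y|/4$ and $y-sz=(2-s)z-2\zeta$. Hence
\[ \langle S_\sigma z,y-sz\rangle\geq|z|\,(s_1|z|-2|\zeta|)\geq0 . \]
So both terms of the integrand in \eqref{e:path} would be nonnegative if $M$ were replaced by $\lambda S_\sigma$. It follows that \eqref{e:path} is at least
\[ -|y|^2\int_0^1g(sz)+s\,g(y+s(z-y))\dd s . \]

Now we average in $\zeta$. The point $sz$ ranges over a ball of radius $s\eta|y|$ contained in the ball of radius $s|y|$ centered at the origin. The point $y+s(z-y)$ ranges over a ball of radius $s\eta|y|$ contained in the ball of radius $|y|$ centered at the origin. By the Cauchy-Schwarz inequality, the averages of $g$ over these two balls are at most $\eta^{-3/2}g^*(0)$ and $(s\eta)^{-3/2}g^*(0)$. Since $s^{-1/2}$ is integrable on $(0,1)$, we obtain \eqref{e:below}.

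If $Cg^*(x)\leq1/2$, then \eqref{e:below} says that $u$ lies above its tangent plane at $x$, and so $x\notin N$. The weak type $(1,1)$ estimate for the maximal function of the periodic function $g^2$ gives
\[ |N|\leq C\int_Qg^2\dd x\leq C\eps^2 . \qedhere \]
\end{proof}

\end{document}
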